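\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathfrak X}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Lip}{\mathrm{Lip}_c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}
\title{Factorization and estimates of Dirichlet heat kernels for non-local operators with critical potentials of either sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
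We consider symmetric stable-like operators on metric measure spaces, restricted to an arbitrary open set and perturbed by an arbitrary locally bounded potential. We prove that the heat kernel admits an approximate factorization if and only if the quadratic form satisfies a Nash inequality and an upper bound on the lowest eigenvalues of balls. We then obtain explicit two-sided estimates for the regional fractional Laplacian with a potential comparable to $\lambda\delta_D(x)^{-\alpha}$, for every $\lambda$ down to and including the critical value given by Hardy's inequality. Below that value the heat kernel is infinite. In the half-space this proves the estimates conjectured by Frank and Merz.
\end{abstract}

\section{Introduction}

Let $\alpha\in(0,2)$, let $D\subset\R^d$ be open, and let $\delta_D(x)$ be the distance from $x$ to $D^c$. Put $\wt q(t,x,y)=t^{-d/\alpha}\wedge t|x-y|^{-d-\alpha}$. Bogdan, Grzywny and Ryznar \cite{BGR} showed that, if $D$ is fat, the heat kernel $q^D$ of the killed $\alpha$-stable process satisfies, for small times,
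\begin{equation}\label{e:fact}
q^D(t,x,y)\asymp\psi_t(x)\psi_t(y)\,\wt q(t,x,y),\qquad\text{where }\psi_t(x):=\int_Dq^D(t,x,y)\,dy .
\end{equation}
Cho, Kim, Song and Vondra\v cek \cite{CKSV} extended this factorization to jump processes on metric measure spaces with critical killing, again in fat sets. They applied it to the regional fractional Laplacian in a $C^{1,1}$ open set, with a potential $\kappa\ge0$ behaving like $\lambda\delta_D^{-\alpha}$ at the boundary, and obtained
\begin{equation}\label{e:hke}
q^D(t,x,y)\asymp\Big(1\wedge\frac{\delta_D(x)}{t^{1/\alpha}}\Big)^p\Big(1\wedge\frac{\delta_D(y)}{t^{1/\alpha}}\Big)^p\Big(t^{-d/\alpha}\wedge\frac t{|x-y|^{d+\alpha}}\Big).
\end{equation}
Here $p\in[\alpha-1,\alpha)\cap(0,\alpha)$ solves $C(p)=\lambda$, with $C$ as in \eqref{e:C} below. This contains the estimates of \cite{CKS1,CKS2} for killed and censored stable processes. Song, Wu and Wu \cite{SWW} treated $C^{1,\beta}$ sets. Cho and Song \cite{CS} reached $C^{1,\rm Dini}$ sets, and also removed the assumptions on the generator from the factorization theorem. Jump kernels that blow up at the boundary are studied in \cite{CKSV2}. In all these works the potential is non-negative.

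Hardy's inequality leaves room for creation. By Bogdan and Dyda \cite{BD}, the quadratic form in the half-space is non-negative exactly when $\lambda\ge C(p_*)$, where $p_*:=(\alpha-1)/2$, and $C(p_*)<0$ unless $\alpha=1$. Frank and Merz \cite[Section 2]{FM} conjectured that \eqref{e:hke} holds in the half-space for all such $\lambda$, and some results of \cite{FM,BM} are conditional on this. The half-line was treated by Jakubowski and Maciocha \cite{JM}, and creation at a single point of $\R^d$ by Bogdan, Grzywny, Jakubowski and Pilarczyk \cite{BGJP}. To our knowledge the conjecture was open for $d\ge2$.

Our first result, Theorem \ref{t:fact}, says exactly when \eqref{e:fact} holds. The open set $D$ is arbitrary. The potential $W$ is only assumed to be locally bounded in $D$, so its sign and its growth at $\partial D$ are unrestricted. Let $\EE_W$ be the quadratic form of $(-\Delta)^{\alpha/2}+W$, and let $\lambda(G)$ be the bottom of its Dirichlet spectrum in $G$. Then \eqref{e:fact} holds on bounded time intervals \emph{if and only if}, for $r<1$,
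\[
\|u\|_2^2\le r^\alpha\EE_W(u)+cr^{-d}\|u\|_1^2\quad(u\in\Lip(D))
\quad\text{and}\quad
\lambda(D\cap B(x,r))\le cr^{-\alpha}\quad(x\in D).
\]
We prove this in metric measure spaces, together with a version for all times. For killing potentials the first condition always holds, so the second is the exact replacement for fatness.

Our second result, Theorem \ref{t:expl}, establishes \eqref{e:hke} for the whole range
\[
p\in[p_*,\alpha),\qquad\text{that is,}\qquad\lambda\in[C(p_*),\infty).
\]
For $\alpha<1$ this includes negative $p$, and then the heat kernel blows up at the boundary. For $p>p_*$ we require a Dini condition on the boundary normal and on $\delta_D^\alpha\kappa-\lambda$. For $p=p_*$ we require a Dini condition with an extra logarithm. All $C^{1,\beta}$ open sets are covered in both cases, and the conjecture of Frank and Merz follows. Neither the range of $\lambda$ nor the conditions on $\kappa$ can be relaxed, see Propositions \ref{p:blow} and \ref{p:dini}.

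We do not know whether the logarithm is needed for the \emph{boundary} when $p=p_*$. Also, our method needs symmetry and an upper scaling index less than $2$, and our potentials are functions. The factorization theorems of \cite{CKSV,CS}, for killing in fat sets, do not have these restrictions.

With creation, $q^D$ is no longer dominated by the free kernel, and we replace this domination by a local $L^1$--$L^2$ estimate which is valid up to the boundary. It is in the spirit of the interior estimates with $L^1$ tails of Kassmann and Weidner \cite{KW}. The lower bound uses an analytic form of Meyer's decomposition \cite{M}. We also use the localization formula and the ground state representation for non-local forms \cite{FLS,FS}. Barriers made of two powers of the distance come from \cite{CKSV}; we use series of powers.

Organization of the paper: Section \ref{s:2} contains the characterization of \eqref{e:fact}. Section \ref{s:3} contains the explicit estimates and their optimality.

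Notation: $f\lesssim g$ means $f\le cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. The constants depend only on the fixed data and on the constants in the hypotheses in force, unless indicated otherwise. $\Lip(G)$ denotes the Lipschitz functions with compact support in $G$. We write $U\Subset D$ if $U$ is open with compact closure in $D$. Functions on $U$ or $D$ are extended by zero.

\section{Factorization of Dirichlet heat kernels in metric measure spaces}\label{s:2}

\subsection{Setup}

Let $(\X,\rho)$ be a metric space whose bounded closed sets are compact. Let $m$ be a Radon measure with full support such that $V(x,r):=m(B(x,r))$ satisfies $V(x,2r)\lesssim V(x,r)$. Let $\Phi$ be an increasing homeomorphism of $(0,\infty)$ such that, for some $0<\delta_l\le\delta_u<2$,
\[
(R/r)^{\delta_l}\lesssim\Phi(R)/\Phi(r)\lesssim(R/r)^{\delta_u},\qquad0<r\le R .
\]
Write $r_t:=\Phi^{-1}(t)$ and
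\[
\wt q(t,x,y):=\frac1{V(x,r_t)}\wedge\frac t{V(x,\rho(x,y))\Phi(\rho(x,y))}.
\]
Let $J$ be a symmetric kernel with $J(x,y)\asymp[V(x,\rho(x,y))\Phi(\rho(x,y))]^{-1}$, and let
\[
\EE(u,v):=\frac12\iint(u(x)-u(y))(v(x)-v(y))J(x,y)\,m(dx)m(dy).
\]
The closure of $(\EE,\Lip(\X))$ is a regular Dirichlet form. We assume that its Hunt process $X$ can be started from every point and has a transition density bounded by $c\,\wt q$. This holds for isotropic stable processes and, more generally, for the stable-like processes of \cite{CK,CKW}.

Fix a non-empty open set $D\subset\X$ and a Borel function $W:D\to\R$ which is bounded on compact subsets of $D$. Put $\EE_W(u,v):=\EE(u,v)+\int Wuv\,dm$ and $\EE_W(u):=\EE_W(u,u)$. For open $G\subset D$ let
\[
\lambda(G):=\inf\{\EE_W(u):u\in\Lip(G),\ \|u\|_2=1\}.
\]
With $\tau_G$ the exit time of $X$ from $G$, define for $f\ge0$
\[
T^G_tf(x):=\E_x\Big[e^{-\int_0^tW(X_s)ds}f(X_t);\,t<\tau_G\Big],\qquad T_t:=T^D_t,\qquad\psi_t:=T_t1 .
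\]

For $U\Subset D$ the potential is bounded on $U$, and the following facts are standard, cf.\ \cite{FOT}. We have $T_t^U=e^{-tH_U}$ on $L^2(U)$, where $H_U$ is the self-adjoint operator associated with $\EE_W$ on the closure $\FF_U$ of $\Lip(U)$. The semigroup has a symmetric density $q^U$ satisfying the Chapman--Kolmogorov equation everywhere. On bounded time intervals $q^U\le c_U\wt q$, so $H_U$ has compact resolvent. As $U\uparrow D$, the kernels $q^U$ increase to a density $q^D$ of $T_t$, with values in $[0,\infty]$. Finally, $\psi_t>0$ on $D$, since $q^U(s,x,\cdot)\ne0$ for small $s$ and the operators $T^U_t$ are injective.

For $T\in(0,\infty]$ consider the following conditions.

\medskip\noindent
$(\mathbf N_T)$ There is $c>0$ such that for all $t\in(0,T)$ and $u\in\Lip(D)$,
\[
\|u\|_2^2\le t\,\EE_W(u)+c\,\|V(\cdot,r_t)^{-1/2}u\|_1^2 .
\]
$(\mathbf S_T)$ There is $c>0$ such that $\lambda(D\cap B(x,r_t))\le c/t$ for all $t\in(0,T)$ and $x\in D$.

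\medskip\noindent
$(\mathbf F_T)$ For each $t\in(0,T)$ we have $\psi_t<\infty$ a.e., and
\[
q^D(t,x,y)\asymp\psi_t(x)\psi_t(y)\wt q(t,x,y),\qquad(t,x,y)\in(0,T)\times D\times D .
\]

The first condition is a Nash inequality of the kind used in \cite{BCS}. By density it extends to $u\in\FF_U$.

\begin{remark}\label{r:T}\rm
If $(\mathbf N_T)$ or $(\mathbf S_T)$ holds for one finite $T$, then it holds for every finite $T$. For $(\mathbf N_T)$, multiply the inequality by $M>1$ and use doubling. For $(\mathbf S_T)$, use the monotonicity of $\lambda$.
\end{remark}

\subsection{Preliminaries}

Put
\[
Q_tf(x):=\int\wt q(t,x,y)f(y)\,m(dy),\qquad A_tf(x):=\fint_{B(x,r_t)}f\,dm,\qquad[f]_t:=\big(A_t(f^2)\big)^{1/2}.
\]
We use the next lemma throughout, often without mention.

\begin{lemma}\label{l:elem}
Let $f,g\ge0$.
\begin{enumerate}
\item[(1)] $\wt q(t,x,y)\asymp\wt q(t,y,x)\asymp\wt q(t',x',y')$ if $t'\asymp t$ and $\rho(x,x')+\rho(y,y')\lesssim r_t$.
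\item[(2)] $\wt q(t,x,y)\lesssim tJ(x,y)$, $\;Q_t1\lesssim1$, $\;Q_t\1_{B(x,Mr_t)^c}(x)\lesssim M^{-\delta_l}$ for $M\ge1$, and\\ $\int\wt q(t,x,z)\wt q(t,z,y)\,m(dz)\lesssim\wt q(t,x,y)$.
\item[(3)] $\int(1\wedge\rho(x,y)^2/r^2)J(x,y)\,m(dy)\lesssim1/\Phi(r)$.
\item[(4)] $\int_Efg\,dm\lesssim\int_{E'}[f]_t[g]_t\,dm$, where $E'$ is the $r_t$-neighborhood of $E$.
\item[(5)] $\la f,Q_tf\ra\lesssim\|A_tf\|_2^2$, $\;\|A_tf\|_2\lesssim\|V(\cdot,r_t)^{-1/2}f\|_1$, and $\|[f]_t\|_2\asymp\|f\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\wt q(t,x,y)\asymp t/(V(x,R)\Phi(R))$ with $R=r_t+\rho(x,y)$. Doubling and summation over dyadic annuli give (1), (3) and the first three bounds in (2); here (3) uses $\delta_u<2$. For the last bound in (2), note that $\rho(x,z)$ or $\rho(z,y)$ is at least $\rho(x,y)/2$.

Since $\int_{B(y,r)}V(z,r)^{-1}m(dz)\asymp1$, Fubini's theorem and the Cauchy--Schwarz inequality give (4) and the last claim in (5). By (1), the kernels of $Q_t$ and $A_t^*Q_tA_t$ are comparable, and $Q_t$ is bounded on $L^2$ by Schur's test. This gives the first claim in (5). The second is Minkowski's inequality.
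\end{proof}

For $u\in\FF_U$ and bounded Lipschitz $\chi$, expanding the products gives
\begin{equation}\label{e:ims}
\EE_W(\chi u)=\EE_W(u,\chi^2u)+\frac12\iint(\chi(x)-\chi(y))^2u(x)u(y)J(x,y)\,m(dx)m(dy).
\end{equation}

\begin{lemma}\label{l:semib}
If $(\mathbf N_T)$ holds, then $\|T^U_t\|_{L^2\to L^2}\lesssim1$ for all $t<T$ and $U\Subset D$.
\end{lemma}

\begin{proof}
By doubling there are $(c/r_t)$-Lipschitz functions $\chi_i$ with $\sum\chi_i^2=1$, supported in balls of radius $r_t$ with bounded overlap. By $(\mathbf N_T)$ and the Cauchy--Schwarz inequality, $t\EE_W(\chi_iu)\ge-c\|\chi_iu\|_2^2$. Summing \eqref{e:ims} over $i$ and using Lemma \ref{l:elem}(3), we get $t\EE_W(u)\ge-c\|u\|_2^2$.
\end{proof}

\subsection{A local estimate and the upper bound}

For $U\Subset D$ and $x\in U$, let $u_x(s):=q^U(s,x,\cdot)$ for $s>0$ and $u_x(s):=0$ for $s\le0$. On $(0,\infty)$ this is a $C^1$ function with values in $L^2(U)$, and $u_x'=-H_Uu_x$. No constant below depends on $U$ unless we say so.

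\begin{lemma}\label{l:key}
Assume $(\mathbf N_T)$. Let $t\in(0,T)$ and $z\in\X$. If $s_0=t$, or if $0<s_0\le t$ and $\rho(x,z)\ge3r_t$, then
\[
[u_x(s_0)]_t(z)\lesssim\frac1t\int_0^{s_0}Q_tu_x(s)(z)\,ds .
\]
\end{lemma}

\begin{proof}
Write $u=u_x$, $r=r_t$ and $V=V(z,r)$. The letter $N$ denotes exponents depending only on the doubling and scaling constants. For $\sigma\in[1,2]$ put
\[
M(\sigma):=\sup_{s_0-\sigma t/4\le s\le s_0}\|u(s)\|_{L^2(B(z,\sigma r))},\qquad I:=\frac{V^{1/2}}t\int_0^{s_0}Q_tu(s)(z)\,ds .
\]
Since $q^U\le c_U\wt q$, we have $M(2)<\infty$. In the second case, $u(s)\to0$ in $L^2(B(z,2r))$ as $s\downarrow0$ for the same reason.

Let $1\le\sigma<\sigma+h\le2$, $B':=B(z,(\sigma+h)r)$ and $M':=M(\sigma+h)$. Take a $2/(hr)$-Lipschitz function $0\le\chi\le1$ which equals $1$ on $B(z,\sigma r)$ and vanishes off $B(z,(\sigma+h/2)r)$. On $[s_0-(\sigma+h)t/4,s_0]$ the function $Y(s):=\|\chi u(s)\|_2^2$ is continuous. For $s\neq0$, \eqref{e:ims} gives
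\[
Y'=-2\EE_W(\chi u)+\iint(\chi(v)-\chi(w))^2u(v)u(w)J(v,w)\,m(dv)m(dw).
\]
By Lemma \ref{l:elem}(3), the integral over $B'\times B'$ is at most $cM'^2/\Phi(hr)$. If $\chi(v)\ne0$ and $w\notin B'$, then $\rho(v,w)\ge h\rho(z,w)/4$, so $J(v,w)\lesssim h^{-N}\wt q(t,z,w)/t$. Hence the rest of the integral is at most $ch^{-N}t^{-1}\|\chi u\|_1Q_tu(z)$. Moreover,
\[
\|\chi u\|_1\lesssim V^{1/2}M'\qquad\text{and}\qquad\|\chi u\|_1\lesssim V\,Q_tu(z).
\]
For $0<\theta\le h$, condition $(\mathbf N_T)$ at time $\Phi(\theta r)$ therefore gives
\[
\Phi(\theta r)\EE_W(\chi u)\ge Y-c\theta^{-N}V^{-1}\|\chi u\|_1^2\ge Y-c\theta^{-N}M'V^{1/2}Q_tu(z).
\]
Altogether,
\[
Y'\le-\frac{2Y}{\Phi(\theta r)}+\frac{cM'^2}{\Phi(hr)}+c\theta^{-N}M'\,\frac{V^{1/2}}tQ_tu(s)(z).
\]
Integrating over $[s-ht/4,s]$, where $s\in[s_0-\sigma t/4,s_0]$, we obtain
\[
M(\sigma)^2\le\Big(e^{-ht/(2\Phi(\theta r))}+c\,\frac{\Phi(\theta r)}{\Phi(hr)}\Big)M'^2+c\theta^{-N}M'I .
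\]
Take $\theta=\eps h^{1\vee(1/\delta_l)}$. Then $\Phi(\theta r)\lesssim\eps^{\delta_l}(ht\wedge\Phi(hr))$, so the bracket is at most $1/8$ for a small fixed $\eps$. Young's inequality gives
\[
M(\sigma)\le\tfrac12M(\sigma+h)+ch^{-N}I .
\]
Iterate along $\sigma_k=2-a^k$, where $a\in(0,1)$ satisfies $a^{-N}<2$. Since $M(2)<\infty$, this yields $M(1)\lesssim I$, which implies the lemma.
\end{proof}

For $x\in D$ define
\[
\Psi_t(x):=\frac1t\int_0^tT_s\1_{B(x,4r_t)}(x)\,ds .
\]
Define $\Psi_t^U$ in the same way with $T_s^U$, so that $\Psi^U_t\uparrow\Psi_t$ as $U\uparrow D$.

\begin{proposition}\label{p:up}
Assume $(\mathbf N_T)$. For $t<T$ and $x,y\in D$,
\[
q^D(2t,x,y)\lesssim\Psi_t(x)\Psi_t(y)\wt q(t,x,y),\qquad\frac1t\int_0^t\psi_s(x)\,ds\lesssim\Psi_t(x),\qquad\sup_{\X}\,[\Psi_t]_t\lesssim1 .
\]
\end{proposition}

\begin{proof}
Let $r=r_t$ and $x\in U\Subset D$. For $0<s\le t$ put
\[
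a_x(s):=\int_{B(x,4r)}u_x(s)\,dm,\qquad\beta(s):=\sup_{\rho(x,w)\ge3r}\frac{[u_x(s)]_t(w)}{\wt q(t,x,w)} .
\]
The function $\beta$ is bounded, by a constant depending on $U$. Split the integral defining $Q_tu_x(s)$ into the parts over $B(x,4r)$ and its complement. Lemma \ref{l:elem}(1), (2), (4) give
\begin{equation}\label{e:split}
Q_tu_x(s)(z)\lesssim\big(a_x(s)+\beta(s)\big)\wt q(t,x,z),\qquad z\in\X .
\end{equation}
By the second case of Lemma \ref{l:key},
\[
\beta(s)\lesssim\Psi^U_t(x)+\frac1t\int_0^s\beta(s')\,ds' ,
\]
so $\beta\lesssim\Psi_t^U(x)$ by Gronwall's lemma. Now \eqref{e:split} and the first case of Lemma \ref{l:key} give
\[
[u_x(t)]_t(z)\lesssim\Psi^U_t(x)\wt q(t,x,z)\qquad\text{for all }z\in\X .
\]
Since $q^U(2t,x,y)=\la u_x(t),u_y(t)\ra$, Lemma \ref{l:elem}(4), (2) yield the first bound for $U$. They also give $T^U_s1(x)\lesssim a_x(s)+\beta(s)$, which yields the second. On $B(z,r)$ we have $\Psi^U_t\le t^{-1}\int_0^tT^U_s\1_{B(z,5r)}\,ds$, so the third follows from Lemma \ref{l:semib}. Let $U\uparrow D$.
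\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{p:low}
Assume $(\mathbf N_T)$ and $(\mathbf S_T)$. For $t<T$ and $x,y\in D$,
\[
q^D(2t,x,y)\gtrsim\Psi_t(x)\Psi_t(y)\wt q(t,x,y),\qquad A_t\Psi_t(x)\gtrsim1 .
\]
\end{proposition}

\begin{proof}
Let $r=r_t$ and $V=V(x,r)$. By $(\mathbf S_T)$, for all large $U\Subset D$ containing $x$ and $y$, the set $B:=U\cap B(x,r)$ satisfies $\lambda(B)\le c/t$. Put
\[
K(v,w):=c_0t^{-1}\big(\wt q(t,v,w)\wedge\wt q(t,w,v)\big),
\]
with $c_0>0$ so small that $K\le J/2$. The integral operator $K$ has norm at most $c/t$ on $L^2$. The form $\EE_W(u)+\la u,Ku\ra$ on $\FF_U$ has jump kernel $J-K$ and the bounded potential $W+K1$. Hence its semigroup $S_s$ preserves positivity and dominates the corresponding semigroup on $B$.

Let $\varphi\ge0$ be a normalized ground state of this form on $\FF_B$, with eigenvalue $\lambda'$. Then $\EE_W(\varphi)\le\lambda'\le c/t$. Condition $(\mathbf N_T)$ at time $\theta t$, with a small fixed $\theta$, gives $\|\varphi\|_1^2\gtrsim V$. By the spectral theorem on $L^2(B)$,
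\begin{equation}\label{e:surv}
\la\1_B,S_s\1_B\ra\ge e^{-s\lambda'}\la\1_B,\varphi\ra^2\gtrsim V,\qquad0\le s\le2t .
\end{equation}

On $B$ we have $Ku_y(s)\gtrsim t^{-1}\wt q(t,x,y)a_y(s)$, with $a_y$ as in the previous proof. Since $u_y'=-(H_U+K)u_y+Ku_y$ in $L^2(U)$, Duhamel's formula gives
\[
u_y(t)\ge\int_0^tS_{t-s}Ku_y(s)\,ds\gtrsim\frac{\wt q(t,x,y)}t\int_0^ta_y(s)\,S_{t-s}\1_B\,ds .
\]
The same holds with $x$ in place of $y$, and $\wt q(t,x,x)=1/V$. Taking the inner product of the two bounds and using \eqref{e:surv}, we get
\[
q^U(2t,x,y)\gtrsim\Psi^U_t(x)\Psi^U_t(y)\wt q(t,x,y).
\]
Let $U\uparrow D$. Duhamel's formula also gives $T_s^U\ge S_s$, so $\int_B\Psi_t\,dm\ge t^{-1}\int_0^t\la\1_B,S_s\1_B\ra\,ds\gtrsim V$.
\end{proof}

\subsection{Characterization of the factorization}

We need Gehring's lemma for doubling measures, see \cite[Theorem 3.3]{Z} or \cite[Chapter 3]{BB}. It states that if $0\le f\in L^2_{\rm loc}$ and $(\fint_Bf^2)^{1/2}\le c\fint_{2B}f$ for all balls $B$, then $(\fint_Bf^{2+\eta})^{1/(2+\eta)}\le c'(\fint_{2B}f^2)^{1/2}$ for all balls. Here $\eta,c'>0$ depend only on $c$ and the doubling constant. By covering $B$ with smaller balls, one sees that the factor $2$ in the hypothesis can be replaced by any larger constant.

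\begin{lemma}\label{l:nec}
Assume $(\mathbf F_T)$. There are $M\ge2$ and $\eta>0$ such that, for $t<T/2$:
\begin{enumerate}
\item[(1)] $\psi_{2t}\asymp\psi_t$ and $\sup_\X[\psi_t]_t\lesssim1$;
\item[(2)] $\fint_{B(x,Mr_t)}\psi_t\,dm\gtrsim1$ for all $x\in D$;
\item[(3)] $\sup_\X A_t(\psi_t^{2+\eta})\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu:=Q_t(\psi_t^2)$. By $(\mathbf F_T)$, on $D$ we have
\[
\psi_t\asymp\psi_tQ_t\psi_t\qquad\text{and}\qquad\psi_{2t}=T_t\psi_t\asymp\psi_t\mu .
\]
Let $x\in D$ be a point where $\psi_t$ and $\psi_{2t}$ are finite. Then $Q_t\psi_t(x)\asymp1$, $\mu(x)<\infty$, and
\[
\frac{\psi_t(x)^2\mu(x)^2}{V(x,r_t)}\asymp q^D(2t,x,x)=\int q^D(t,x,z)^2m(dz)\lesssim\frac{\psi_t(x)^2\mu(x)}{V(x,r_t)} .
\]
So $\mu(x)\lesssim1$, while $\mu(x)\gtrsim(Q_t\psi_t(x))^2\gtrsim1$. Such points are dense in $D$, so Lemma \ref{l:elem}(1) gives $Q_t\psi_t\asymp\mu\asymp1$ on all of $D$. This proves (1), since $[\psi_t]_t(z)=0$ unless $B(z,r_t)$ meets $D$. By (1) and Lemma \ref{l:elem}(2), (4), the part of $Q_t\psi_t(x)$ coming from $B(x,Mr_t)^c$ is at most $cM^{-\delta_l}$. Taking $M$ large gives (2).

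For (3), by Gehring's lemma and (1) it suffices to show that $f:=1+\psi_t$ satisfies
\[
\Big(\fint_{B(z,R)}f^2\,dm\Big)^{1/2}\lesssim\fint_{B(z,(2M+1)R)}f\,dm\qquad\text{for all }z\in\X,\ R>0 .
\]
If $R\ge r_t/2$, or if $B(z,R)$ misses $D$, the left side is bounded and the right side is at least $1$. Otherwise take $x\in D\cap B(z,R)$ and $s:=\Phi(2R)<t$. By $(\mathbf F_T)$,
\[
\psi_t=T_s\psi_{t-s}\asymp\psi_s\,Q_s(\psi_s\psi_{t-s}).
\]
On $B(x,Mr_s)$ the last factor is comparable to a constant $b$, by Lemma \ref{l:elem}(1). Thus (1) and (2), at time $s$, give $[\psi_t]_s(x)\lesssim b\lesssim\fint_{B(x,Mr_s)}\psi_t\,dm$. This implies the required bound.
\end{proof}

\begin{theorem}\label{t:fact}
Let $D\subset\X$ be open, let $W$ be locally bounded on $D$, and let $T\in(0,\infty]$. Then $(\mathbf F_T)$ holds if and only if both $(\mathbf N_T)$ and $(\mathbf S_T)$ hold. In this case
\begin{equation}\label{e:more}
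\psi_{2t}\asymp\psi_t\qquad\text{and}\qquad\frac1t\int_0^t\psi_s\,ds\lesssim\psi_t,\qquad t<T/2 .
\end{equation}
\end{theorem}

\begin{proof}
Assume $(\mathbf N_T)$ and $(\mathbf S_T)$. Propositions \ref{p:up} and \ref{p:low} give
\[
q^D(2t,x,y)\asymp\Psi_t(x)\Psi_t(y)\wt q(t,x,y)\qquad\text{and}\qquad Q_t\Psi_t\asymp1\ \text{ on }D .
\]
Integrating in $y$, we find $\psi_{2t}\asymp\Psi_t\in L^2_{\rm loc}$. This proves $(\mathbf F_T)$. Then \eqref{e:more} follows from Lemma \ref{l:nec}(1) and Proposition \ref{p:up}.

Conversely, assume $(\mathbf F_T)$ and let $t<T/2$. For $u\in\Lip(D)$ and $k\ge1$, split $\psi_t$ according to whether $\psi_t\le k$. By Lemma \ref{l:elem}(5) and Lemma \ref{l:nec}(3),
\begin{align*}
\la|u|,T_t|u|\ra\lesssim\|A_t(|u|\psi_t)\|_2^2
&\lesssim k^2\|A_t|u|\|_2^2+\big\|[u]_t[\psi_t\1_{\{\psi_t>k\}}]_t\big\|_2^2\\
&\lesssim k^2\|V(\cdot,r_t)^{-1/2}u\|_1^2+k^{-\eta}\|u\|_2^2 .
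\end{align*}
If $U\Subset D$ contains the support of $u$, the spectral theorem gives $\|u\|_2^2\le t\EE_W(u)+\la u,T^U_tu\ra$. Taking $k$ large, we obtain the inequality in $(\mathbf N_T)$ at time $2t$. Hence $(\mathbf N_T)$ holds, and $tH_U\ge-c$ by Lemma \ref{l:semib}.

Now let $x\in D$, $B:=B(x,Mr_t)$ and $V:=V(x,r_t)$. By $(\mathbf F_T)$ and Lemma \ref{l:nec}(2), $\la\1_B,T_t\1_B\ra\gtrsim V$. So for large $U$ the function $v:=T^U_t\1_B$ satisfies $\|v\1_B\|_2^2\gtrsim V$. By the spectral theorem, $\|v\|_2+t\|H_Uv\|_2\lesssim V^{1/2}$. Let $0\le\chi\le1$ be $(1/r_t)$-Lipschitz, equal to $1$ on $B$, and zero off $B(x,2Mr_t)$. By \eqref{e:ims},
\[
\EE_W(\chi v)\le\la H_Uv,\chi^2v\ra+ct^{-1}\|v\|_2^2\lesssim V/t\lesssim\|\chi v\|_2^2/t .
\]
Hence $\lambda(D\cap B(x,3Mr_t))\lesssim1/t$. Together with Remark \ref{r:T}, this gives $(\mathbf S_T)$.
\end{proof}

The set $D$ is called \emph{fat} if there is $a>0$ such that $D\cap B(x,r)$ contains a ball of radius $ar$ for all $x\in D$ and all small $r$, uniformly in $x$.

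\begin{corollary}\label{c:fact}
Let $T<\infty$.
\begin{enumerate}
\item[(1)] Suppose that $\int W^-u^2\,dm\le\theta\,\EE_{W^+}(u)+c\|u\|_2^2$ on $\Lip(D)$ for some $\theta<1$, as is the case when $W\ge0$. Then $(\mathbf N_T)$ holds, so $(\mathbf F_T)$ is equivalent to $(\mathbf S_T)$.
\item[(2)] Suppose that $D$ is fat and $W\le c/\Phi(\delta_D\wedge1)$. Then $(\mathbf S_T)$ holds, so $(\mathbf F_T)$ is equivalent to $(\mathbf N_T)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Jensen's inequality and the lower bound on $J$ give
\[
\|u-A_tu\|_2^2\lesssim t\EE(u,u)\le(1-\theta)^{-1}t\big(\EE_W(u)+c\|u\|_2^2\big).
\]
For small $t$ the last term can be absorbed. Now use Lemma \ref{l:elem}(5), multiply $t$ by a constant, and apply Remark \ref{r:T}.

(2) If $B(z,ar)\subset D\cap B(x,r)$, use the test function $(1-2\rho(z,\cdot)/(ar))_+$ and Lemma \ref{l:elem}(3).
\end{proof}

\section{Dirichlet heat kernel estimates of the regional fractional Laplacian with critical potentials}\label{s:3}

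From now on $d\ge2$, $\X=\R^d$, $\Phi(r)=r^\alpha$, and $X$ is the isotropic $\alpha$-stable process, with $J(x,y)=\mathcal A(d,-\alpha)|x-y|^{-d-\alpha}$. We write $\delta=\delta_D$. For $\kappa$ locally bounded on $D$, let
\[
L_\alpha f(x):=\text{p.v.}\int_D(f(y)-f(x))J(x,y)\,dy,\qquad L:=L_\alpha-\kappa .
\]
We apply Section \ref{s:2} with $W(x):=\kappa(x)-\int_{D^c}J(x,y)\,dy$. Then $L=-(-\Delta)^{\alpha/2}-W$ on functions vanishing off $D$, and
\[
\EE_W(u)=\frac12\iint_{D\times D}(u(x)-u(y))^2J(x,y)\,dx\,dy+\int_D\kappa u^2\,dx .
\]
We call $q^D$ the heat kernel of $L$. If $\EE_W$ is bounded below, then by monotone convergence of forms $q^D$ is the heat kernel of the Friedrichs extension from $C_c^\infty(D)$.

By \cite[(5.4)]{BBC}, in the half-space $\R^d_+$ we have $L_\alpha x_d^q=C(q)x_d^{q-\alpha}$ for $q\in(-1,\alpha)$, where
\begin{equation}\label{e:C}
C(q):=\mathcal A(d,-\alpha)\int_{\R^{d-1}}\frac{dz}{(1+|z|^2)^{(d+\alpha)/2}}\int_0^1\frac{(s^q-1)(1-s^{\alpha-q-1})}{(1-s)^{1+\alpha}}\,ds .
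\end{equation}
The function $C$ is symmetric about $p_*=(\alpha-1)/2$, and differentiation under the integral shows that $C''>0$. It maps $[p_*,\alpha)$ increasingly onto $[C(p_*),\infty)$, and $C(p_*)\le0$.

\subsection{$C^{1,\omega}$ open sets}

Let $\omega\ge0$ be non-decreasing with $\omega(0+)=0$. An open set $D\neq\R^d$ is $C^{1,\omega}$ if there is $R_1\in(0,1/2]$ with the following property. For every $Q\in\partial D$ there are orthonormal coordinates $y=(\wt y,y_d)$ with origin $Q$ and a $C^1$ function $\Gamma$ such that
\[
D\cap B(Q,R_1)=\{y_d>\Gamma(\wt y)\}\cap B(Q,R_1),
\]
$\Gamma(0)=0$, $\nabla\Gamma(0)=0$ and $|\nabla\Gamma(a)-\nabla\Gamma(b)|\le\omega(|a-b|)$. The inward unit normal at $Q$ is denoted by $n_Q$. The set $D$ may be unbounded.

In this subsection we fix such a set and $p\in[p_*,\alpha)$. We assume that $\kappa$ is bounded on $\{\delta\ge1\}$, that
\begin{equation}\label{e:kappa}
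|\kappa(x)-C(p)\delta(x)^{-\alpha}|\le\omega(\delta(x))\,\delta(x)^{-\alpha}\qquad\text{if }\delta(x)<1,
\end{equation}
and that
\begin{equation}\label{e:dini}
\int_0^1\frac{\omega(s)}s\,ds<\infty\ \text{ if }p>p_*,\qquad\int_0^1\frac{\omega(s)\log(1/s)}s\,ds<\infty\ \text{ if }p=p_* .
\end{equation}

We first replace $\omega$ by a series of powers. Put
\[
\eps_0:=\frac{\alpha-(p\vee0)}3,\qquad\eps_k:=2^{-k}\eps_0,\qquad\Delta_k:=C(p+\eps_k)-C(p).
\]
Let $a_0:=e\,\omega(1)$ and $a_k:=e\,\omega(e^{-1/\eps_{k-1}})$ for $k\ge1$. If $s\in(0,1]$ and $k$ is the least index with $\log(1/s)\le1/\eps_k$, then $\omega(s)\le a_ks^{\eps_k}$. We have $\Delta_k\gtrsim\eps_k$ if $p>p_*$, and $\Delta_k\gtrsim\eps_k^2$ if $p=p_*$. In both cases \eqref{e:dini} and Cauchy condensation give $\sum a_k/\Delta_k<\infty$. After enlarging $\omega$, we may therefore assume that
\begin{equation}\label{e:series}
\omega(s)=\sum_{k\ge0}a_ks^{\eps_k},\qquad\sum_{k\ge0}\frac{a_k}{\Delta_k}<\infty .
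\end{equation}
In particular, $\omega(Ms)\le M^{\eps_0}\omega(s)$ for $M\ge1$.

Next we recall the construction of a regularized distance, cf.\ \cite{Lie}. Within $B(Q,2|y-Q|)$ the boundary lies in a slab of width $c\,\omega(|y-Q|)|y-Q|$ around the tangent plane at $Q$. Hence, for $y\in D$ near $Q$,
\begin{equation}\label{e:flat}
|\delta(y)-n_Q\cdot(y-Q)|\lesssim\omega(|y-Q|)|y-Q| .
\end{equation}
Let $(\phi_i)$ be a Whitney partition of unity in $D$, and let $Q_i$ be a boundary point nearest to the support of $\phi_i$. Put $\varrho(y):=\sum_i\phi_i(y)\,n_{Q_i}\cdot(y-Q_i)$. We use \eqref{e:flat}, the identity $\sum\phi_i=1$ and the bound $|n_Q-n_{Q'}|\lesssim\omega(|Q-Q'|)$. They give $R_2>0$ such that, for $Q\in\partial D$ and $y\in D\cap B(Q,R_2)$,
\begin{equation}\label{e:reg}
|\varrho-\delta|\lesssim\omega(\delta)\delta,\qquad|\nabla\varrho(y)-n_Q|\lesssim\omega(|y-Q|),\qquad|\nabla^2\varrho|\lesssim\omega(\delta)/\delta .
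\end{equation}
We take $R_2$ so small that $|\varrho-\delta|\le\delta/10$ on $\{\delta<R_2\}$.

Fix a smooth function $0\le\chi\le1$ with $\chi=1$ on $(0,1]$ and $\chi=0$ on $[2,\infty)$. For $r<R_2/10$ define
\[
g_q:=\chi(\varrho/r)(\varrho/r)^q\ \text{ on }\{\delta<R_2\},\qquad g_q:=0\ \text{ elsewhere},\qquad w:=(1\wedge\delta/r)^p .
\]

\begin{lemma}\label{l:power}
There are $r_0,C_1>0$ such that the following holds for $r\le r_0$, $q\in[p,p+\eps_0]$, $x\in D$ and $s:=\delta(x)/r$. If $s\le1/8$, then
\[
\big|r^\alpha Lg_q(x)-(C(q)-C(p))s^{q-\alpha}\big|\le C_1s^{p-\alpha}\big(\omega(\delta(x))+s^{2\eps_0}\big).
\]
If $s\ge1/8$, then $r^\alpha|Lg_q(x)|\le C_1$. Moreover, $r^\alpha|L(1-g_0)|\le C_1$ on $D$.
\end{lemma}

\begin{proof}
Since $q>-1/2$ and $D$ is Lipschitz, the averages of $g_q$ over balls of radius $r$ are uniformly bounded. On $\{\delta\ge r/16\}$ we have $|\nabla^jg_q|\lesssim r^{-j}$ for $j\le2$, and $|\kappa|\lesssim r^{-\alpha}$. This gives the second claim. The third follows in the same way, because $1-g_0$ vanishes on $\{\delta<r/2\}$.

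Now let $s\le1/8$ and write $\delta=\delta(x)$. Use the coordinates at a boundary point nearest to $x$, so that $x=(0,\delta)$. For small $r_0$, \eqref{e:reg} shows that $\Theta(y):=(\wt y,\varrho(y))$ is a diffeomorphism from
\[
G:=\{y\in D\cap B(0,3r):|\wt y|<r,\ \varrho(y)<r\}\quad\text{onto}\quad Z:=\{|\wt z|<r,\ 0<z_d<r\},
\]
and that $G\supset D\cap B(x,r/2)$. With $\xi:=\Theta(x)$, we compare
\[
I:=\text{p.v.}\int_G\frac{\varrho(y)^q-\varrho(x)^q}{|y-x|^{d+\alpha}}\,dy\qquad\text{and}\qquad I_0:=\text{p.v.}\int_Z\frac{z_d^q-\xi_d^q}{|z-\xi|^{d+\alpha}}\,dz .
\]

For $|h|<\delta/2$, the Hessians of $h\mapsto\varrho(x+h)^q$ and $h\mapsto(\xi_d+h_d)^q$ differ by $O(\omega(\delta)\delta^{q-2})$, by \eqref{e:reg}. So the parts of $I$ and $I_0$ over $B(x,\delta/2)$ and $B(\xi,\delta/2)$ differ by $O(\omega(\delta)\delta^{q-\alpha})$.

In the rest of $I$ substitute $z=\Theta(y)$. There $|y|\le3|y-x|$. By \eqref{e:flat} and \eqref{e:reg}, both the Jacobian and the ratio $|z-\xi|/|y-x|$ equal $1+O(\omega(|y-x|))$. The sets $\Theta(B(x,\delta/2))$ and $B(\xi,\delta/2)$ differ within a shell of width $O(\omega(\delta)\delta)$, on which the integrand is $O(\delta^{q-d-\alpha})$. Summing over dyadic annuli, we get
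\begin{align*}
|I-I_0|&\lesssim\omega(\delta)\delta^{q-\alpha}+\int_{Z\setminus B(\xi,\delta/4)}\frac{(z_d^q+\delta^q)\,\omega(|z-\xi|)}{|z-\xi|^{d+\alpha}}\,dz\\
&\lesssim\omega(\delta)\delta^{q-\alpha}\sum_{j\ge0}2^{j(\eps_0+(q\vee0)-\alpha)}\lesssim\omega(\delta)\delta^{q-\alpha}.
\end{align*}

The contribution of $D\setminus G$ to $L_\alpha g_q(x)$ is $O(r^{-\alpha}(1+s^q))$. So is the contribution of $\R^d_+\setminus Z$ to the half-space integral of $(z_d/r)^q$ at $\xi$, whose full value is $C(q)r^{-q}\xi_d^{q-\alpha}$. Since $\xi_d=\delta(1+O(\omega(\delta)))$, we conclude that
\[
|r^\alpha L_\alpha g_q(x)-C(q)s^{q-\alpha}|\lesssim\omega(\delta)s^{q-\alpha}+1+s^q .
\]
Finally, $s^q\le s^p$ and $1+s^q\le2s^{p-\alpha+2\eps_0}$. The first claim now follows from \eqref{e:kappa}.
\end{proof}

\begin{lemma}\label{l:barrier}
There are $r_1,s_1,c>0$ such that the following holds for $r\le r_1$.
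\begin{enumerate}
\item[(1)] There is $f\in C^2(D)$ with $f\asymp w$, $\;r^\alpha Lf\le cf$ on $D$, and $r^\alpha Lf\le-f$ on $\{\delta<s_1r\}$.
\item[(2)] For $\eps\in(0,\eps_0]$ there is $F_\eps\in C^2(D)$ with $|F_\eps|\le cw$ and $r^\alpha LF_\eps\ge-c$ on $D$, and with $F_\eps\le0$ on $\{\delta\le\eta\}$ for some $\eta=\eta(\eps,r)>0$. Moreover, $\lim_{\eps\to0}F_\eps\ge w/c$ on $\{\delta\le r/2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_k:=a_kr^{\eps_k}/\Delta_k$. By \eqref{e:series} and dominated convergence, $\sum b_k\le1/(32C_1)$ for small $r$. Put
\[
h:=4C_1\sum_{k\ge0}b_kg_{p+\eps_k},
\]
so that $0\le h\le g_p/4$. With $s=\delta/r$, we have $\sum b_k\Delta_ks^{\eps_k}=\omega(\delta)$. Hence Lemma \ref{l:power} gives, for $s\le1/8$,
\[
r^\alpha s^{\alpha-p}Lh\ge4C_1\omega(\delta)-\tfrac18C_1\big(\omega(\delta)+s^{2\eps_0}\big).
\]
Define
\[
f:=g_p-\tfrac14g_{p+\eps_0}-h+(1-g_0),\qquad F_\eps:=g_{p+\eps}-\tfrac12g_p+g_{p+\eps_0}+h .
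\]
Since $g_{p+\eps_0}\le2g_p$, we have $f\asymp w$ and $|F_\eps|\lesssim w$. In $Lf$ and $LF_\eps$, the errors containing $\omega(\delta)$ are dominated by the term coming from $h$. As $C(p+\eps)\ge C(p)$, we obtain for $s\le1/8$
\[
r^\alpha s^{\alpha-p}Lf\le-\tfrac14\Delta_0s^{\eps_0}+cs^{2\eps_0},\qquad r^\alpha s^{\alpha-p}LF_\eps\ge\Delta_0s^{\eps_0}-cs^{2\eps_0}.
\]
For $s\ge1/8$, both $r^\alpha Lf$ and $r^\alpha LF_\eps$ are bounded. Since $\eps_0<\alpha$, the stated bounds on $Lf$ and $LF_\eps$ follow.

Finally, for fixed $\eps$ the ratio $F_\eps/g_p$ tends to $-1/2$ uniformly as $\delta\to0$. At a fixed point, $\lim_{\eps\to0}F_\eps\ge g_p/2$.
\end{proof}

\begin{theorem}\label{t:expl}
Let $\alpha\in(0,2)$ and $p\in[(\alpha-1)/2,\alpha)$. Suppose that $D\subset\R^d$, $d\ge2$, is a $C^{1,\omega}$ open set, that $\kappa$ is bounded on $\{\delta_D\ge1\}$, and that \eqref{e:kappa} and \eqref{e:dini} hold. Then for every $T<\infty$ the heat kernel of $L_\alpha-\kappa$ satisfies
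\[
q^D(t,x,y)\asymp\Big(1\wedge\frac{\delta_D(x)}{t^{1/\alpha}}\Big)^p\Big(1\wedge\frac{\delta_D(y)}{t^{1/\alpha}}\Big)^p\Big(t^{-d/\alpha}\wedge\frac t{|x-y|^{d+\alpha}}\Big)
\]
on $(0,T]\times D\times D$. If $D=\R^d_+$ and $\kappa(x)=C(p)x_d^{-\alpha}$, this holds for all $t>0$.
\end{theorem}

\begin{proof}
Let $r\le r_1$ and $t=r^\alpha$, and let $f$ and $F_\eps$ be as in Lemma \ref{l:barrier}.

\emph{Step 1: factorization.} For $u\in\Lip(D)$ put $v:=u/f$. Integrate the identity
\[
(u(x)-u(y))^2=f(x)f(y)(v(x)-v(y))^2+(f(x)-f(y))\Big(\frac{u(x)^2}{f(x)}-\frac{u(y)^2}{f(y)}\Big)
\]
against $J/2$ over $D\times D$. This gives the ground state representation
\[
\EE_W(u)=\mathcal R-\int_D\frac{Lf}fu^2\,dx,\qquad\mathcal R:=\frac12\iint_{D\times D}f(x)f(y)(v(x)-v(y))^2J(x,y)\,dx\,dy .
\]
With $D_1:=\{\delta\ge s_1r\}$, Lemma \ref{l:barrier}(1) yields
\[
t\EE_W(u)\ge t\mathcal R+\|u\|_2^2-c_1\|u\1_{D_1}\|_2^2 .
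\]
For $x\in D_1$ and $\theta<s_1/2$ we have $f\asymp1$ on $B(x,\theta r)$. Comparing $v(x)$ with its average over this ball, we get
\[
\|u\1_{D_1}\|_2^2\le c_2\theta^\alpha t\mathcal R+c_2(\theta r)^{-d}\|u\|_1^2,
\]
with $c_2$ independent of $\theta$. Choose $\theta$ with $c_1c_2\theta^\alpha\le1$. Then $\|u\|_2^2\le t\EE_W(u)+cr^{-d}\|u\|_1^2$, which is the Nash inequality for $t\le r_1^\alpha$. Also, $D$ is fat and $|W|\lesssim(\delta\wedge1)^{-\alpha}$. By Remark \ref{r:T}, Corollary \ref{c:fact}(2) and Theorem \ref{t:fact}, $(\mathbf F_T)$ and \eqref{e:more} hold for every finite $T$.

It remains to show that $\psi_t\asymp w$ for $t\le r_1^\alpha$. Larger times are then covered by \eqref{e:more}, and the last claim of the theorem follows by scaling.

\emph{Step 2: $\psi_t\lesssim w$.} Let $U\Subset D$, $\tau:=t\wedge\tau_U$ and $e_s:=\exp(-\int_0^sW(X_{s'})ds')$. For $F\in C^2(D)$ with $|F|\lesssim w$ and $x\in U$, Dynkin's formula reads
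\begin{equation}\label{e:dynkin}
F(x)=\E_x[e_\tau F(X_\tau)]-\E_x\int_0^\tau e_s\,LF(X_s)\,ds .
\end{equation}
Apply it to $f$, with $W+c/t$ in place of $W$, and let $U\uparrow D$. This gives $T_tf\lesssim f$.

Keeping only the paths that stay in $B(y,ar/2)$, we see that
\begin{equation}\label{e:int}
\psi_t(y)\ge c(a)>0\qquad\text{if }\delta(y)\ge ar .
\end{equation}
Since $D$ is fat, it follows that $Q_t(\psi_tf)\gtrsim1$ on $D$. By $(\mathbf F_T)$,
\[
\psi_t\lesssim\psi_tQ_t(\psi_tf)\asymp T_tf\lesssim w .
\]

\emph{Step 3: $\psi_t\gtrsim w$.} By \eqref{e:int} we may assume that $\delta(x)\le r/2$. Take $\eta<\delta(x)$ as in Lemma \ref{l:barrier}(2), and apply \eqref{e:dynkin} to $F_\eps$ with $U=\{\delta>\eta\}\cap B(0,n)$. At the exit time from $U$, either $F_\eps\le0$ or the process has left $B(0,n)$. The functions $F_\eps^+$ and $W\1_{\{\delta>\eta\}}$ are bounded, so the contribution of the latter event vanishes as $n\to\infty$. By $(\mathbf F_T)$, \eqref{e:more} and Step 2,
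\[
F_\eps(x)\lesssim T_tw(x)+\frac1t\int_0^t\psi_s(x)\,ds\lesssim\psi_t(x)\big(Q_t(w^2)(x)+1\big).
\]
Since $2p\ge\alpha-1>-1$, we have $Q_t(w^2)\lesssim1$. The constants do not depend on $\eps$, so letting $\eps\to0$ gives $w(x)\lesssim\psi_t(x)$.
\end{proof}

\begin{remark}\rm
Theorem 3.2 of \cite{CKSV} is the case where $\omega$ is a power, $D$ is $C^{1,1}$, $\kappa\ge0$ and $p\in[\alpha-1,\alpha)\cap(0,\alpha)$. The last claim of Theorem \ref{t:expl} is the estimate conjectured in \cite{FM}, for $d\ge2$. By the remark following \cite[Theorem 1]{FM}, the equivalence of Sobolev norms proved there now holds for all $\lambda\ge C(p_*)$.
\end{remark}

\subsection{Optimality}

\begin{proposition}\label{p:blow}
Let $D$ be a $C^{1,\omega}$ open set, with any modulus $\omega$. Suppose that $\kappa$ is locally bounded and that $\kappa\le\lambda\delta^{-\alpha}$ near $\partial D$, for some $\lambda<C(p_*)$. Then $q^D\equiv\infty$.
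\end{proposition}

\begin{proof}
The constant $-C(p_*)$ in the half-space Hardy inequality is sharp \cite{BD}. So there is $0\le\varphi\in\Lip(\R^d_+)$ for which the half-space form with potential $\lambda x_d^{-\alpha}$ is negative. In the coordinates at a boundary point, let $\varphi_a(y):=\varphi(y/a)$. As $a\to0$, the sets $a^{-1}D$ converge locally to $\R^d_+$. Hence $\EE_W(\varphi_a)\le-ca^{-\alpha}\|\varphi_a\|_2^2$ for small $a$. By the spectral theorem and Jensen's inequality,
\[
\la\varphi_a,T_t\varphi_a\ra\ge e^{cta^{-\alpha}}\|\varphi_a\|_2^2 .
\]

Fix $t>0$ and a ball $B(x,2R)\Subset D$. We use the interior estimate \cite[Proposition 2.10]{CKSV}: for $b>0$, the transition density $p_U$ of $X$ killed outside an open set $U$ satisfies $p_U(s,y,z)\ge c(b)\wt q(s,y,z)$ whenever $s\le1$ and $\delta_U(y)\wedge\delta_U(z)\ge bs^{1/\alpha}$. Let $y\in B(x,R)$, $z\in\operatorname{supp}\varphi_a$ and $U:=B(x,2R)\cup B(z,\delta(z)/2)$. On $U$ the potential $W$ is bounded above, uniformly in $a$. Thus $q^D(a^\alpha,y,z)\ge c(x)a^\alpha$. Since $T_{t-a^\alpha}\1_{B(x,R)}(x)$ is bounded below, we get $q^D(t,x,z)\ge c(t,x)a^\alpha$. Therefore
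\[
q^D(3t,x,x')\ge c(t,x,x')\,a^{2\alpha}\la\varphi_a,T_t\varphi_a\ra\longrightarrow\infty\qquad\text{as }a\to0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{p:dini}
Let $D=\R^d_+$, $p\in[p_*,\alpha)$ and $\kappa(x)=(C(p)+\omega(x_d)\1_{\{x_d<1\}})x_d^{-\alpha}$. Then \eqref{e:hke} holds for $t\le1$ if and only if $\omega$ satisfies \eqref{e:dini}.
\end{proposition}

\begin{proof}
Sufficiency is part of Theorem \ref{t:expl}. For necessity, let $T^0_t$ be the semigroup for the potential $\kappa^0(x)=C(p)x_d^{-\alpha}$. Duhamel's formula gives
\[
T^0_11\ge\int_0^{1/2}T^0_s\big((\kappa-\kappa^0)T_{1-s}1\big)\,ds .
\]
Both semigroups satisfy \eqref{e:hke}. Evaluate at $x$ with $x_d$ small, and keep only $s>x_d^\alpha$ and the points $z$ with $|\wt z-\wt x|\vee z_d<s^{1/\alpha}$. After dividing by $x_d^p$, we obtain
\[
1\gtrsim\int_{x_d^\alpha}^{1/2}s^{-(1+2p)/\alpha}\int_0^{s^{1/\alpha}}\omega(z_d)z_d^{2p-\alpha}\,dz_d\,ds .
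\]
Let $x_d\to0$ and interchange the integrals. For small $z_d$, the integral $\int_{z_d^\alpha}^{1/2}s^{-(1+2p)/\alpha}ds$ is comparable to $z_d^{\alpha-1-2p}$ if $p>p_*$, and to $\log(1/z_d)$ if $p=p_*$. This gives \eqref{e:dini}.
\end{proof}

\end{document}
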